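\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\Ch}{\operatorname{Ch}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{ques}[Theorem]{Question}
\numberwithin{equation}{section}

\begin{document}
\title[Chaotic directions in Novikov's problem]{Chaotic Directions in Novikov's Problem Have Hausdorff Dimension at Least $3/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Novikov's problem concerns the plane sections of the level surfaces of a triply periodic function. A direction is \emph{chaotic} if some section has a component lying in no straight strip. We show that for a generic function with more than one stability zone, the chaotic directions have Hausdorff dimension at least $3/2$. For generic functions, this proves the lower bound in Novikov's conjecture that the dimension is strictly between $1$ and $2$. We obtain the same bound for $\cos x+\cos y+\cos z$. The proof uses a renormalization along which certain classes are asymptotic to integral ones, a feature shared with the construction of eigenfunctions in Pisot pseudo-Anosov directions.
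\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

\subsection{Plane sections of periodic surfaces}
Let $F:\R^3\to\R$ be smooth and $\Z^3$-periodic, and let $H$ be a non-zero linear form on $\R^3$. A point is \emph{singular} if $dF$ is a multiple of $H$ there. A \emph{trajectory} in direction $H$ is a connected component of a set $\{F=t,\ H=\mathrm{const}\}$ containing no singular point. These curves are the semiclassical orbits of an electron in a metal with \emph{dispersion law} $F$ under a magnetic field $H$, and Novikov~\cite{N} asked for their large-scale shape.

An unbounded trajectory is \emph{regular} if its projection to $\TT^3$ lies in an embedded $2$-torus. It then runs along a straight strip. The direction $H$ is \emph{stably regular} if such a torus persists under all small changes of $F$, $H$ and $t$. The homology class of the torus, up to sign, is then called the \emph{soul}. By work of Zorich~\cite{Z} and Dynnikov~\cite{D97,D99}, for generic $F$ these directions fill a dense union of \emph{stability zones}, on each of which the soul is constant.

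We call $H$ \emph{chaotic} if some trajectory in direction $H$ lies in no straight strip, and write $\Ch(F)\subset S^2$ for the set of chaotic directions. Let $\mathcal C\subset C^\infty(\TT^3)$ be the open set of laws having stably regular directions with two different souls. A generic law outside $\mathcal C$ has a single zone covering the sphere~\cite[Theorem 2.5]{DMN}, so $\mathcal C$ is the class of interest.

\begin{Theorem}\label{thm:main}
The Hausdorff dimension of $\Ch(F)$ is at least $3/2$
\begin{enumerate}
\item for every $F$ in an open dense subset of $\mathcal C$;
\item for $F=\cos 2\pi x_1+\cos 2\pi x_2+\cos 2\pi x_3$, and for every $F$ sufficiently close to it.
\end{enumerate}
\end{Theorem}

\paragraph*{\bf Novikov's conjecture} Novikov conjectured that when there is more than one zone, the directions outside the zones form a null set whose Hausdorff dimension is strictly between $1$ and $2$; see~\cite{DL,DD}. Chaotic directions lie outside the zones, so Theorem~\ref{thm:main} gives the conjectured lower bound for generic laws. We do not address the measure or the upper bound, and we do not claim the lower bound for every law in $\mathcal C$.

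\paragraph*{\bf The Rauzy gasket} The closest earlier results concern a single polyhedral surface, whose set of exceptional directions was identified by De Leo--Dynnikov~\cite{DD} with the fractal now called the Rauzy gasket. Avila--Hubert--Skripchenko~\cite{AHS} proved that its dimension is less than $2$, and Guti\'errez-Romo--Matheus~\cite{GM} proved that it exceeds $1.19$. Jiao--Li--Pan--Xu~\cite{JLPX} raised this to $3/2$, and they and Jurga~\cite{J} identified the dimension with an affinity exponent. These results use the exact self-projective structure of the gasket. For a smooth law the heights of the saddles depend non-linearly on $H$, and this structure is not available. We know of no earlier lower bound greater than $1$ for generic laws, or for the law in part (2).

\subsection{Brick patterns}
Just outside a stability zone, the trajectories look like the contours of a brick wall: long rows, broken by occasional cuts and joined by occasional rungs. Two functions of $H$ describe the picture: a function $a$, giving the frequency of cuts and rungs, and a function $c$, giving their relative position. In \S\ref{sec:patterns} we call such a description a \emph{model}. A \emph{good point} of a model is a zero of $a$ at which the derivatives of $a$ and $c$ satisfy one explicit inequality. Theorem~\ref{thm:main} is deduced from the following criterion.

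\begin{Theorem}\label{thm:model}
If $F$ has a model with a good point, then $\dim_H\Ch(F)\ge 3/2$.
\end{Theorem}

\subsection{Asymptotically integral classes}
Athreya--B\'edaride--Hooper--Hubert~\cite{ABHH}, building on a criterion of Veech~\cite{V}, construct eigenfunctions of translation flows from real cohomology classes that are asymptotic to integral classes under a pseudo-Anosov map. The Pisot property supplies such classes. Since the difference is contracted, its contributions over all renormalization steps add up to a bounded error.

Our argument resembles this mechanism in the opposite order: we choose a non-periodic renormalization so that it produces the asymptotics we need. Each step is given by an integral class $\ell_j\in H^1(\TT^3;\Z)$. We arrange that a suitable combination of the gradients of $a$ and $c$ takes nearly integral values on the $\ell_j$, with summable errors. This preserves the inequality defining a good point through infinitely many steps. We also arrange that the distance from $\ell_j$ to the line $\R H$ tends to zero, which replaces the Pisot property. This controls the non-linearity of $F$, and it is also the reason the limiting directions are chaotic. No theorem of~\cite{ABHH} is used.

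\paragraph*{\bf Sources} The description of the boundary of a zone by the collapse of two cylinders, and of the smaller zones attached along it, goes back to Dynnikov; see~\cite{D99,DMN}. Our tree of rectangles is inspired by the trees of slits used by Masur--Smillie~\cite{MS} and Cheung~\cite{C} to find non-ergodic directions.

\paragraph*{\bf Organization} In \S\ref{sec:patterns} we define patterns and renormalize them. In \S\ref{sec:tree} we prove Theorem~\ref{thm:model}. In \S\ref{sec:walls} we find models at the boundaries of zones and prove part (1) of Theorem~\ref{thm:main}; this is the only place where we rely on Dynnikov's structure theory. Part (2) is proved in \S\ref{sec:example}.

\section{Patterns, renormalization, and models}\label{sec:patterns}

Throughout, $\|\cdot\|$ denotes the distance to the nearest integer.

\subsection{Patterns}
A \emph{frame} is a basis $X,Y,Z$ of $\Z^3$, and $x,y,z$ denotes the dual basis. Fix a frame, a form $H$ with $H(Z)>0$, and real numbers $a,c,\theta$ with $0<a<H(Z)$. We always take $\theta$ outside a countable set, so that equality never occurs in the inequalities involving it.

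Call the edges of the square grid $\Z^2$ \emph{slots}. Each of the two slots going right or up from $(i,n)$ has a \emph{label} $m\in\Z^3$ with $x(m)=i$ and $y(m)=n$, determined as follows.
\begin{itemize}
\item The label of the horizontal slot satisfies $0<\theta+H(m)<H(Z)$. The slot is a \emph{cut} if $\theta+H(m)<a$.
\item The label of the vertical slot satisfies $0<\theta+H(m)-c<H(Z)$. The slot is a \emph{rung} if $\theta+H(m)-c<a$.
\end{itemize}
The \emph{pattern} is the graph on $\Z^2$ whose edges are the rungs and the horizontal slots that are not cuts. Its \emph{contours} are the boundary curves of a thin neighborhood of it. A contour \emph{visits} the slots that it runs along or crosses, and these are alternately horizontal and vertical. The pattern is \emph{$L$-sparse} if, along the upper side of each row and along the lower side of each row, any two of the cuts and rungs encountered are at least $L$ columns apart.

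\subsection{Renormalization}
Normalize $H(Z)=1$ and put $\alpha=H(X)$, $\beta=H(Y)$. Let $\ell=px+qy+rz$ be an integral form with $r>0$ and $\gcd(p,r)=1$. Put
\begin{equation}\label{eq:dBD}
d=r\alpha-p,\qquad B=r\beta-q,\qquad D=rd,\qquad\text{so that}\qquad rH=\ell+d\,x+B\,y.
\end{equation}
Define
\[
x'=y,\qquad y'=-\ell,\qquad Z'=rX-pZ.
\]
The pair $(x',y')$ maps $\Z^3$ onto $\Z^2$ with kernel $\Z Z'$. So we may choose a frame $X',Y',Z'$ whose first two dual forms are $x',y'$. Note that $H(Z')=d$.

\begin{lemma}\label{lem:renorm}
Suppose that $0<a<d$ and $\|rc\|\ge D+|B|+\Delta$ for some $\Delta>0$. Let $k=\lfloor rc\rfloor$, and consider the pattern in the new frame with
\begin{equation}\label{eq:new}
a'=H(Z')-a,\qquad c'=c+H(X')+kH(Y'),\qquad \theta'=d-\theta+c'.
\end{equation}
\begin{enumerate}
\item The new horizontal slots correspond to certain old vertical slots, and the new vertical slots to certain old horizontal slots. In each case the labels correspond by a map $m\mapsto \mathrm{const}-m$.
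\item This correspondence induces a bijection between old and new contours.
\item The old pattern is $(\Delta/d)$-sparse, and each of its contours runs along at least $\Delta/d-1$ consecutive horizontal edges.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a horizontal slot \emph{marked} if $\theta+H(m)<d$, and a vertical slot marked if $\theta+H(m)-c<d$. We have $a<d<1$, so all cuts and rungs are marked. The vectors with given values of $y$ and $\ell$ form a coset of $\Z Z'$. Since $H(Z')=d$, each coset contains exactly one marked horizontal label and exactly one marked vertical label.

Put $s(i,n)=r\theta+id+nB$. By \eqref{eq:dBD},
\[
r\big(\theta+H(m)\big)=\ell(m)+s\big(x(m),y(m)\big).
\]
A marked horizontal slot therefore has $s\in-\ell(m)+(0,D)$ at its left end. These slots divide row $n$ into \emph{bricks}. Let $[n,h]$ be the brick between the marked slots with $\ell(m)=-h$ and $\ell(m)=-h-1$.

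Consider the marked vertical slot with $y(m)=n$ and $\ell(m)=k-h$. At its lower end $s\in h+(rc-k)+(0,D)$, and at its upper end $s$ is greater by $B$. By hypothesis both values lie in $(h+D+\Delta,\,h+1-\Delta)$. So this slot joins $[n,h]$ to $[n+1,h]$, more than $\Delta/d$ columns from the marked slots at the ends of these bricks. Each brick thus meets four marked slots: left, right, above and below. This proves (3).

Contracting each brick $[n,h]$ to a vertex $(-n,-h)$ gives a new square grid and does not change the contours. Give a marked vertical slot $m$ the label $m'=-m-X'-kY'$, and a marked horizontal slot $m$ the label $m'=-m$. These vectors have the required coordinates $x',y'$, and in the two cases
\[
\theta'+H(m')=d-\big(\theta+H(m)-c\big),\qquad \theta'+H(m')-c'=d-\big(\theta+H(m)\big).
\]
So they are the labels of the new pattern. Moreover, the new cuts are the marked vertical slots that are not rungs, and the new rungs are the marked horizontal slots that are not cuts. This proves (1) and (2).
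\end{proof}

\subsection{Models}
A contour is \emph{shadowed} by a trajectory if the labels of all slots it visits lie within a bounded distance of that trajectory. A \emph{model} for $F$ consists of a frame, an open cone $U\subset\{H(Z)>0\}$, smooth functions $a,c$ on $U$ that are homogeneous of degree one, and a number $L$, with the following property. If $H\in U$ and $0<a(H)<H(Z)$, and the pattern with parameters $a(H),c(H),\theta$ is $L$-sparse, then each of its contours is shadowed by a trajectory of $F$ in direction $H$.

Write $\partial_\psi$ for the derivative in the direction of a form $\psi$. In the \emph{chart} $H(Z)=1$, the operators $\partial_x,\partial_y$ are the partial derivatives in $\alpha,\beta$. Put
\[
\varepsilon=\partial_y a,\qquad \gamma=\|\partial_y c\|.
\]
A \emph{good point} is a point of $U$ at which $a=0$ and $0<\varepsilon<\gamma$.

\paragraph*{\bf Renormalizing a model} For fixed $\ell$ and $k$, the formulas \eqref{eq:new} define new homogeneous functions $a',c'$. By Lemma~\ref{lem:renorm}, they form a model on any open cone where $a>0$, $d>0$, $\lfloor rc\rfloor=k$ and $\|rc\|> D+|B|+Ld$. Their derivatives are
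\begin{equation}\label{eq:deriv}
\partial_{x'}a'=-\partial_y a,\quad \partial_{x'}c'=\partial_y c+1,\quad \partial_{y'}a'=\partial_\ell a,\quad \partial_{y'}c'=k-\partial_\ell c.
\end{equation}
In particular $\varepsilon'=\partial_\ell a$ and $\gamma'=\|\partial_\ell c\|$. Euler's identity and \eqref{eq:dBD} give, in the old chart,
\begin{equation}\label{eq:euler}
ra=\partial_\ell a+d\,\partial_x a+B\,\partial_y a,\qquad rc=\partial_\ell c+d\,\partial_x c+B\,\partial_y c.
\end{equation}

\section{A Cantor set of chaotic directions}\label{sec:tree}

\paragraph*{\bf Outline} We prove Theorem~\ref{thm:model}. Along the curve $a=0$ we find about $N^2$ forms $\ell$ with $r$ of size about $N$, for each of which the renormalized model again has good points. Iterating gives a tree of rectangles (\S\ref{sec:pieces}). We then show that its limit points are chaotic (\S\ref{sec:chaos}) and estimate their dimension (\S\ref{sec:dim}). The nearly integral values come from the following lemma.

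\begin{lemma}\label{lem:dirichlet}
For every homomorphism $\chi:\Z^2\to\R/\Z$ and every integer $M\ge1$, there are coprime integers $1\le s_1,s_2\le M^2$ with $\|\chi(s_1,s_2)\|\le 2/M$.
\end{lemma}

\begin{proof}
Write $\chi(s_1,s_2)=s_1\omega_1+s_2\omega_2$. By Dirichlet's theorem there are integers $1\le n\le M^2$ and $k_1,k_2$ with $|\omega_i-k_i/n|\le 1/(Mn)$. Changing the $\omega_i$ by integers, we may assume $1\le k_1\le n$ and $-n\le k_2\le-1$. Take $(s_1,s_2)=(-k_2,k_1)/\gcd(k_1,k_2)$.
\end{proof}

\subsection{The tree}\label{sec:pieces}
Fix a Euclidean norm on linear forms. Given $H$, let $\psi^\perp$ be the component of $\psi$ orthogonal to $H$. At the good point $\partial_Ha=a=0$ and $\partial_ya\ne0$, so $y^\perp\neq0$. Choose $\sigma>0$ and a closed square $R_0$ centered at the good point, in the chart, on which $y^\perp\ne0$ and $\gamma\ge(1+3\sigma)\varepsilon>0$.

Implied constants depend only on these data. We choose a small constant $b>0$, and then a large integer $j_0$. For $j\ge j_0$ put
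\[
N_j=2^{j^3},\qquad \kappa_j=(1+3\sigma)\prod_{j_0\le i<j}(1-2^{2-i})\ \ge\ 1+2\sigma.
\]

\paragraph*{\bf Pieces} A \emph{piece of generation $j$} consists of a frame and functions $a,c$, obtained from the original ones by $j-j_0$ renormalizations, and a closed rectangle $R$ in the chart of that frame, such that:
\begin{itemize}
\item[(P1)] On $R$ we have $\varepsilon\ge2^{-j^2}$ and $\gamma\ge\kappa_j\varepsilon$.
\item[(P2)] On $R$, the first and second partial derivatives of $a,c$ and the norms $|x^\perp|,|y^\perp|$ are $O(1)$, and $|y^\perp|\ge2^{-2j^2}|x^\perp|$.
\item[(P3)] There is an interval $J$ of length $2^{-2j}$, at distance at least $2^{-2j}$ from $\Z$, such that for each $\alpha\in J$ there is a zero $(\alpha,\beta)$ of $a$ at distance at least $2^{-2j}$ from the complement of $R$.
\end{itemize}
By the implicit function theorem, $R_0$ is a piece of generation $j_0$. We also regard pieces as sets of directions. A \emph{Farey interval} of order $N$ is an interval between consecutive fractions with denominators at most $N$. Its length is between $N^{-2}$ and $N^{-1}$.

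\begin{Prop}\label{prop:children}
Every piece of generation $j$ inside $R_0$ contains $2^{-3j}N_j^2$ pieces of generation $j+1$, its \emph{children}, each obtained using a form $\ell=px+qy+rz$, such that:
\begin{itemize}
\item[(a)] The fractions $p/r$ lie inside distinct Farey intervals of order $N_j$ contained in $J$, and $N_j<r\le2^{O(j^2)}N_j$.
\item[(b)] On the child, with $a,c,D,B$ computed in the chart of the parent,
\[
0<ra<1,\quad \tfrac12\varepsilon'\le D\le2\varepsilon'<1,\quad b^2\le B/D\le4b^2,\quad \|rc\|\ge D+B+\sigma D/2.
\]
\item[(c)] On the child, $\frac12B|y^\perp|\le|y'^\perp|\le2B|y^\perp|$.
\end{itemize}
\end{Prop}

\begin{proof}
Write $N=N_j$. The interval $J$ contains $3\pi^{-2}|J|N^2+O(N\log N)$ Farey intervals of order $N$, which is more than we need. We construct one child for each of them.

\emph{Choice of $\ell$.} Let the interval have endpoints $p_1/r_1$ and $p_2/r_2$, and let $H_0$ be the zero of $a$ given by (P3) over $p_1/r_1$. Write $\varepsilon_0=\varepsilon(H_0)$ and $\gamma_0=\gamma(H_0)$, and choose the sign so that $\partial_yc(H_0)\equiv\pm\gamma_0\pmod 1$. The homomorphism
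\[
\chi(\ell)=\partial_\ell c(H_0)\mp\frac{\gamma_0}{\varepsilon_0}\,\partial_\ell a(H_0)\pmod 1
\]
on integral forms vanishes at $y$, so it depends only on $(p,r)$. Apply Lemma~\ref{lem:dirichlet} in the basis $(p_1,r_1),(p_2,r_2)$ with $M=2^{2j^2}$. Since $r_1+r_2>N$, this gives a coprime pair $(p,r)$ satisfying (a), with $\|\chi\|\le2/M$.

Increasing $q$ by one increases $\partial_\ell a(H_0)$ by $\varepsilon_0$. So we can choose $q$ with
\[
\varepsilon_*:=\partial_\ell a(H_0)=\tau\varepsilon_0,\qquad 2^{-j}<\tau\le1+2^{-j}.
\]
Since $\gamma_0\le1/2$, we then have
\begin{equation}\label{eq:gamma}
\|\partial_\ell c(H_0)\|\ge\|\tau\gamma_0\|-2/M\ge(1-2^{1-j})\kappa_j\varepsilon_*-2/M.
\end{equation}

\emph{The rectangle.} By \eqref{eq:dBD}, the coordinates in the new chart are
\[
\alpha'=\frac{x(X')}{r}+\frac BD,\qquad \beta'=\frac{x(Y')}{r}-\frac1D.
\]
So the conditions $b^2\le B/D\le4b^2$ and $|D/\varepsilon_*-1|\le b$ define a rectangle $R'$ in the new chart. In the old chart it lies within $O(1/N)$ of the point $\ell/r$.

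Write $\ell/r-H_0=ux+vy$. Then $|u|\le1/N$, and since $a(H_0)=0$, Euler's identity gives $\varepsilon_*/r=u\,\partial_xa(H_0)+v\varepsilon_0$. Hence $|v|\le2^{O(j^2)}/N$. So $R'$ and $\ell/r$ lie within $2^{O(j^2)}/N$ of $H_0$, and therefore inside $R$.

\emph{Property (P1).} For $H\in R$, Taylor's formula and (P2) give
\[
\partial_\ell a(H)=r\big(a(H)+\partial_{\ell/r-H}\,a(H)\big)=r\,a(\ell/r)+O\big(r\operatorname{dist}(\ell/r,H)^2\big),
\]
and likewise for $c$. So on $R'$, the functions $\partial_\ell a$ and $\partial_\ell c$ differ from their values at $H_0$ by at most $2^{O(j^2)}/N$. This error and $2/M$ are both $o(2^{-j}\varepsilon_*)$, because $\varepsilon_*\ge2^{-j^2-j}$. By \eqref{eq:deriv} and \eqref{eq:gamma}, on $R'$ we get
\[
\varepsilon'=\varepsilon_*\big(1+o(2^{-j})\big)\ge2^{-(j+1)^2},\qquad \gamma'\ge\kappa_{j+1}\varepsilon'.
\]
In particular $\varepsilon'<1/2$.

\emph{Properties (b) and (P3).} On $R'$ we have $d\le1/N$ and $B=O(b^2\varepsilon_*)$. So \eqref{eq:euler} gives
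\[
ra=\varepsilon_*\big(1+O(b^2)\big),\qquad \|rc\|\ge\varepsilon_*\big(1+2\sigma-O(b^2)\big).
\]
For small $b$ this proves (b), and shows that $k=\lfloor rc\rfloor$ is constant on $R'$. The sign of $a'$ is that of $D-ra$. So for every value of $B/D$ in $[b^2,4b^2]$, there is a zero of $a'$ with $|D/\varepsilon_*-1|\le b/2$. Since $j_0$ is large in terms of $b$, property (P3) follows.

\emph{Properties (c) and (P2).} By \eqref{eq:dBD},
\begin{equation}\label{eq:perp}
x'^\perp=y^\perp,\qquad y'^\perp=d\,x^\perp+B\,y^\perp.
\end{equation}
Here $d|x^\perp|\le2^{2j^2}|y^\perp|/N\le\frac12B|y^\perp|$. This proves (c), and the last inequality in (P2) for the child. It also shows that $\max(|x^\perp|,|y^\perp|)$ never increases from one generation to the next.

By \eqref{eq:deriv} and \eqref{eq:euler}, the $y'$-derivatives of $a',c'$ have absolute value at most $2$. So all first derivatives are bounded independently of $j$. Finally, $a'$ and $c'$ agree, up to sign and linear terms, with the original $a$ and $c$. Their Hessians therefore annihilate $H$ and have norm $O(1/|H|)$. Passing to the new chart divides $H$ by $d<1$, so $1/|H|=O(1)$. The bounds on $|x'^\perp|$ and $|y'^\perp|$ now bound the second derivatives, independently of $j$.
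\end{proof}

\paragraph*{\bf The limit set} Put $Q_j=\prod_{j_0\le i<j}N_i$. At step $i$ we have $N_i\le1/d\le2^{O(i^2)}N_i$ and $2^{-O(i^2)}\le B\le4b^2$. So on a piece of generation $j>j_0$, in its own chart,
\begin{equation}\label{eq:sizes}
|H|=2^{\pm O(j^3)}Q_j,\qquad 2^{-O(j^3)}\le|x^\perp|\le O\big((8b^2)^{j-j_0-1}\big).
\end{equation}
Two points $H$ and $\tilde H=H+ux+vy$ of the piece satisfy
\begin{equation}\label{eq:angle}
\sin\angle(H,\tilde H)=|ux^\perp+vy^\perp|\,/\,|\tilde H|.
\end{equation}
Since $\log Q_j$ has order $j^4$, the diameters of the pieces tend to zero. Thus each infinite branch of the tree determines one direction. Let $E$ be the set of these directions.

\subsection{The limit directions are chaotic}\label{sec:chaos}

\begin{Prop}\label{prop:chaos}
$E\subset\Ch(F)$.
\end{Prop}

\begin{proof}
Let $H\in E$, and index the frames along its branch by $j$. By (b), $a>0$ in every generation. Since $a'>0$ means $a<d$, Lemma~\ref{lem:renorm} applies at every step, with $\Delta/d=\sigma r/2$. In particular the first pattern is $L$-sparse. Take one of its contours and a trajectory shadowing it. Let $\psi$ be a linear form that is bounded on this trajectory. We must show that $\psi$ is a multiple of $H$. In this proof, implied constants may depend on $\psi$ and on the trajectory.

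Suppose that the corresponding contour of generation $j$ visits two horizontal slots with labels $m,\tilde m$. By Lemma~\ref{lem:renorm}(1), the original contour visits two slots whose labels differ by $\pm(m-\tilde m)$. Hence $\psi(m-\tilde m)=O(1)$, uniformly in $j$.

By Lemma~\ref{lem:renorm}(3), the contour of generation $j$ runs along at least $\sigma N_j/2-1$ consecutive horizontal edges. Consecutive labels differ by $X_j-\lfloor\alpha\rfloor Z_j$ or by $X_j-(\lfloor\alpha\rfloor+1)Z_j$. Both differences occur, because $\|\alpha\|\ge2^{-2j-1}$ by (P3) and (a). Therefore $\psi(Z_j)=O(1)$.

Write $\psi=\lambda_jH+\xi_jx_j+\eta_jy_j$, and let $r,d,D,B$ refer to the step from $j$ to $j+1$. Then
\[
r\xi_j=\psi(Z_{j+1})-d\,\psi(Z_j)=O(1).
\]
By \eqref{eq:perp} we have $\xi_j=d\,\eta_{j+1}$, so $\eta_{j+1}=O(1/D)$. Using (c) and $B\le D$,
\[
|\psi^\perp|\le|\xi_{j+1}|\,|x_{j+1}^\perp|+|\eta_{j+1}|\,|y_{j+1}^\perp|=O\big(|x_{j+1}^\perp|\big).
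\]
This tends to zero by \eqref{eq:sizes}, so $\psi^\perp=0$.
\end{proof}

\subsection{Proving Theorem~\ref{thm:model}}\label{sec:dim}
Let $\mu$ be the probability measure on $E$ obtained by dividing the mass of each piece equally among its children. Let $W\subset S^2$ be a ball of small radius $\rho$.

Consider a piece of generation $i$, and two points $H$ and $\tilde H=H+ux+vy$ of $W$ lying in its children. We bound $u$ in two ways. First, $|x^\perp\wedge y^\perp|=1/|H|$, because $|\det(x,y,H)|=1$. So $|ux^\perp+vy^\perp|\ge|u|/(|H|\,|y^\perp|)$, and \eqref{eq:sizes} and \eqref{eq:angle} give
\begin{equation}\label{eq:u1}
|u|\le2^{O(i^3)}Q_i^2\rho.
\end{equation}

Second, suppose that $i>j_0$, and let $\varepsilon_*$ be the number used to construct the piece. Then $\partial_ya\ge\varepsilon_*/2$ on the piece, while $0<a<1/N_i$ at $H$ and $\tilde H$. Hence $|v|=O\big((|u|+1/N_i)/\varepsilon_*\big)$. By (b) and (c), $|y^\perp|=O(b^2\varepsilon_*)|x^\perp|$. For small $b$ it follows that $|ux^\perp+vy^\perp|\ge(|u|/2-1/N_i)|x^\perp|$, and so
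\begin{equation}\label{eq:u2}
|u|\le2/N_i+2^{O(i^3)}Q_i\rho.
\end{equation}

On a child we have $|\alpha-p/r|\le N_i^{-2}$. By (a), the number of children meeting $W$ is therefore at most $N_i^2\sup|u|+O(1)$.

Fix a small $\delta>0$. Let $j$ and $n$ be the largest integers with $Q_j\le\rho^{-1/2+\delta}$ and $Q_n\le\rho^{-1+\delta}$. As $\rho\to0$ we have $2^{n^3}=\rho^{-o(1)}$. By \eqref{eq:u1}, a piece of generation $i<j$ has $O(1)$ children meeting $W$. By \eqref{eq:u2}, a piece of generation $j\le i<n$ has $O(N_i)$ such children. Consequently
\[
\mu(W)\le2^{O(n)}\prod_{j\le i<n}N_i\prod_{j_0\le i<n}\frac{2^{3i}}{N_i^2}\le\frac{2^{O(n^2)}}{Q_jQ_n}\le\rho^{3/2-2\delta-o(1)}.
\]
The mass distribution principle gives $\dim_HE\ge3/2$. Together with Proposition~\ref{prop:chaos}, this proves Theorem~\ref{thm:model}.\qed

\section{Walls of stability zones}\label{sec:walls}

\subsection{Contacts and walls}
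Fix $H$ and $t$, and refer to $H$ as the height. A \emph{box} is a horizontal closed disc, slightly thickened, with no singular point of $\{F=t\}$ on its boundary. We require that $\{F=t\}$ crosses its side transversally, in arcs running from bottom to top. These arcs are the \emph{gates}. Every non-singular horizontal section of the box joins the gates in pairs. A \emph{contact} is a box with four gates, of one of two kinds.
\begin{itemize}
\item \emph{Bead.} The middle plane contains two non-degenerate saddles, joined by two arcs bounding a disc, and the four remaining arcs lead to the gates. In the planes on one side of each saddle, a \emph{neck} joins the disc to the opposite quadrant. We require that one neck is open above the middle plane and the other below.
\item \emph{Cone.} The box is a small neighborhood of a non-degenerate critical point of $F$, at which the middle section is a transverse crossing.
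\end{itemize}
In both cases the pairing of the gates is the same above and below the middle plane. We call this pairing \emph{straight}, and the other planar pairing \emph{switched}. The \emph{color} of the contact is the sign of $F-t$ between the two strands of the straight pairing, next to these strands.

We say that $(H,t)$ is a \emph{wall} if there are finitely many boxes, disjointly embedded in $\TT^3$, such that:
\begin{itemize}
\item[(W1)] Two of the boxes are contacts of opposite colors, not both cones. The others have two gates each.
\item[(W2)] Replace the surface inside each box by disjoint strips, transverse to the planes, joining the gates in the straight way. Then all the gates lie on two incompressible tori $T_0,T_1$ without singular points, and each contact meets both tori.
\end{itemize}

\begin{lemma}\label{lem:wall}
If $(H_*,t_*)$ is a wall for $F$, then all laws near $F$ have models with a common frame, a common cone $U\ni H_*$, and a common $L$. The functions $a,c$ depend smoothly on the law, and $a(H_*)=0$ for $F$. The map sending a law to $(a(H_*),c(H_*))$ is a submersion at $F$.
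\end{lemma}

\begin{proof}
\emph{The functions $a$ and $c$.} Perturb $F$, $H$ and $t$, tilting the boxes with $H$. A bead is switched exactly at the heights where both necks are open. Let $a_\pm$, where $\pm$ is its color, be the difference of the heights of its saddles, signed so that it is the length of this interval of heights when positive. The necks have the color opposite to that of the bead, so $\partial_ta_+>0>\partial_ta_-$. Hence the equation $a_+=a_-$ determines $t$ as a smooth function of $H$ and the law. Let $a$ be the common value.

A cone is switched only for $t$ on one side of the critical value, say at distance $s^2$ from it. Use the Morse lemma and rescale by $s$. The surface is then close to a one-sheeted hyperboloid with two non-degenerate saddles, and the switch occurs between their heights. These heights are smooth in $s$, and their difference is $s$ times a positive function. So we can again solve $a_+=a_-$, now for $s$.

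In either case, when $a>0$, chosen lifts of the two contacts are switched on intervals of heights $(h,h+a)$ and $(\tilde h,\tilde h+a)$. Put $c=h-\tilde h$. At least one contact is a bead, and we can move its saddles independently by changing $F$. Moving them together changes $c$ and not $a$, while moving them apart changes $a$. This gives the submersion.

\emph{The pattern.} The tori $T_0,T_1$ persist under perturbation. They are parallel, with fundamental group $\Z^3\cap\ker y$ for a primitive integral form $y$. Complete $y$ to a frame with $H_*(Z)>0$. The foliation of each torus is non-singular, so each lifted torus meets each horizontal plane in a single \emph{strand}. The strands follow parallel straight lines at bounded distance. Counting crossings with a closed transversal shows that two points of a strand occur in the order of their $x$-coordinates as soon as these differ by more than a constant. The constants are uniform under perturbation.

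Lifts of $T_0$ and $T_1$ alternate. Choose the lifts and the sign of $y$ so that the first contact joins $\tilde T_0$ to $\tilde T_1$ and the second joins $\tilde T_1$ to $\tilde T_0+Y$. Regard the strands on $\tilde T_0+nY$ and $\tilde T_1+nY$ as the lower and upper sides of row $n$.

In the plane at height $h+a-\theta$, the translate by $m$ of the first contact is switched exactly when $0<\theta+H(m)<a$. The translate of the second is switched exactly when $0<\theta+H(m)-c<a$. These are the cuts and rungs. If the pattern is sparse enough, they occur along each strand in the same order as along the corresponding side of a row. A trajectory follows the strands and changes strand exactly at the switched contacts, just as a contour does. So every contour is shadowed.
\end{proof}

Since $\partial_ya\ne0$ at a good point, good points persist when $a$ and $c$ are perturbed in the $C^1$ topology.

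\begin{Prop}\label{prop:good}
A law with a wall lies in the closure of an open set of laws, each of which has a model with a good point.
\end{Prop}

\begin{proof}
Normalize $H_*(Z)=1$. Take forms $\ell=px+qy+rz$ with $\gcd(p,r)=1$, $r\to\infty$ and $\ell/r\to H_*$. By Lemma~\ref{lem:wall}, perturbations of the law tending to zero achieve $a(\ell)=1/4$ and $c(\ell)\in1/2+\Z$. On the segment $B=0$, $1/5\le D\le3/10$ we then have $ra=1/4+O(1/r)$ and $\|rc\|=1/2-O(1/r)$. For large $r$, the renormalized functions therefore form a model near this segment. The segment contains a point with $D=ra$, that is, with $a'=0$. By \eqref{eq:deriv} and \eqref{eq:euler}, at that point $\varepsilon'=1/4+O(1/r)$ and $\gamma'=1/2-O(1/r)$. So it is a good point, and it persists for nearby laws.
\end{proof}

\subsection{Generic laws have walls}
We use the following part of Dynnikov's description of the zones~\cite{D99}. It is contained in~\cite[\S2]{DMN}: see Lemma 2.3, Theorems 2.4 and 2.6, and the discussion of the functions $\tilde\epsilon_1,\tilde\epsilon_2$ there.

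\begin{Theorem}[Dynnikov]\label{thm:dyn}
For $F$ in an open dense subset of $\mathcal C$, each stability zone is a closed domain with non-empty piecewise smooth boundary. No boundary point is stably regular. For all but countably many boundary points, some level carries unbounded trajectories, and all of these are regular and non-periodic.
\end{Theorem}

\begin{Prop}\label{prop:generic}
Every $F$ in a residual subset of $\mathcal C$ has a wall.
\end{Prop}

\begin{proof}
Define the \emph{defect} of $(H,t)$ to be the sum of the following three numbers, where singular points on $\{F=t\}$ are counted modulo $\Z^3$:
\begin{itemize}
\item the number of independent relations $H(m)=0$ or $H(w-w'+m)=0$, with $m\in\Z^3$ and $w,w'$ distinct singular points;
\item the sum over singular points of $\nu-1$, where $\nu$ is the Milnor number of $F$ restricted to the plane;
\item the number of critical points of $F$ on the level.
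\end{itemize}
Defect at least $3$ is a countable union of conditions of codimension at least $3$. By multijet transversality, for a residual set of laws it holds for only countably many $(H,t)\in S^2\times\R$. We may also assume that $F$ is Morse with distinct critical values. So we can choose $H$ and $t$ as in the last sentence of Theorem~\ref{thm:dyn}, with defect at most $2$. The singular points are then isolated, and at most four arcs leave each of them. Below, \emph{saddle} means a non-degenerate saddle with $dF\ne0$.

The unbounded trajectories fill finitely many minimal components, each a torus with holes. By the Poincar\'e--Hopf formula, exactly two unbounded arcs leave each hole. Let $G$ be an unbounded component of a singular plane section. Then
\begin{equation}\label{eq:star}
\text{the unbounded arcs of $G$ are paired in the same way just above and just below $G$.}
\end{equation}
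Call the number of pairs the \emph{order} of $G$. By \eqref{eq:star}, no saddle carries three unbounded arcs.

\emph{Step 1: the order is at most $2$.} Suppose first that $G$ contains no two translates of the same singular point, and has order at least $3$. The bound on the defect leaves only one way to obtain six unbounded arcs: three saddles with two each. The bounded arcs then form a circle, and two of the three necks open on the same side of the plane. On that side, arcs at different saddles are paired. On the other side, the two arcs at each saddle are paired with each other. This contradicts \eqref{eq:star}.

Suppose instead that $G$ contains two translates of a singular point. Then $G$ is periodic. Its period is transverse to the strips, since the trajectories are not periodic. So $G$ meets every strand in its plane, and is invariant under the primitive horizontal lattice vector. Neighboring strands have $\{F>t\}$ on opposite sides, so there are at least two strands, and four unbounded arcs, per period. The bound on the defect forces two saddles per period, with two unbounded arcs each. The bounded arcs then form a line. If the unbounded arcs at some saddle lie on opposite sides of the line, each turns one way along the line above $G$ and the other way below, contradicting \eqref{eq:star}. Otherwise the two arcs at each saddle are paired with each other, and no strand crosses the line. This is also impossible.

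\emph{Step 2: components of order $2$.} Such a component either contains at least two singular points, or contains just one, at which $dF=0$ by \eqref{eq:star}. So it contributes at least $1$ to the defect, and the contributions of components that are distinct modulo $\Z^3$ add up. If it contributes exactly $1$, then by \eqref{eq:star} its bounded part is a bead or a cone.

\emph{Step 3: counting.} Put a box around the bounded part of each $G$. With the straight pairing, the minimal components become non-singular incompressible tori. Define the color of a four-gate box as for a contact. In a box of color $+$, a path in $\{F\ge t\}$ separates the two strands in every plane. So this box remains straight at all heights, stably, when $t$ is lowered slightly. Likewise a box of color $-$ remains straight when $t$ is raised slightly.

A torus meeting no four-gate box of one of the two colors would therefore make $H$ stably regular. So every torus meets a box of each color. By Step 2, there is exactly one box of each color, and both are contacts. They are not both cones, since critical values are distinct. The two strands in a contact have $\{F>t\}$ on opposite sides, so they belong to different tori. Hence there are exactly two tori, and $(H,t)$ is a wall.
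\end{proof}

\paragraph*{\bf Proving Theorem~\ref{thm:main}(1)} By Propositions~\ref{prop:generic} and~\ref{prop:good}, every law in an open dense subset of $\mathcal C$ has a model with a good point. Now apply Theorem~\ref{thm:model}.\qed

\section{The tight-binding example}\label{sec:example}

We prove Theorem~\ref{thm:main}(2) by finding a wall and checking that it is already a good point. Use the coordinates $(u,v,w)=2\pi(x_1,x_2,x_3)$, so that $F=\cos u+\cos v+\cos w$. The level $S=\{F=0\}$ is smooth, and translation by $e=(\pi,\pi,\pi)$ changes the sign of $F$. The curves $S\cap\{w=0\}$ and $S\cap\{w=\pi\}$ cut $S$ into the two graphs $w=\pm\arccos(-\cos u-\cos v)$, each of which is a torus with two holes.

\paragraph*{\bf Singular points} Take $H=\kappa u+w$ with $0\le\kappa<1$. A point of $S$ is singular when $\sin v=0$ and the oval $\cos u+\cos w=\pm1$ is tangent at $(u,w)$ to a level line of $H$. These ovals have positive curvature, so there are exactly four singular points, all non-degenerate.

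\paragraph*{\bf The beads} Parametrize the horizontal plane through $O=(\pi,\pi,0)$ by $u=\pi-s$, $w=\kappa s$. On it,
\[
F=g_\kappa(s)+\cos v,\qquad g_\kappa(s)=\cos\kappa s-\cos s.
\]
On $(0,\pi]$ the function $g_\kappa$ is positive. For $\kappa>0$ it has a single critical point there, an interior maximum, because $\sin s/\sin\kappa s$ decreases from $1/\kappa$ to $0$. The maximum value decreases from $2$ to $0$ as $\kappa$ goes from $0$ to $1$. Let $\kappa_*$ be the parameter for which it equals $1$, attained at $s_*\in(0,\pi)$.

For $0\le\kappa\le\kappa_*$, let $s_\kappa$ be the first positive root of $g_\kappa=1$, and put
\[
\Gamma_\kappa=\{g_\kappa(s)+\cos v=0,\ |s|\le s_\kappa,\ |v-\pi|\le\pi/2\}.
\]
The curves $\Gamma_\kappa$ and $\Gamma_\kappa+e$ are disjoint simple closed curves in $S$, and they vary continuously with $\kappa$. For $\kappa=0$ they are the two curves above. So for $\kappa=\kappa_*$ they still cut $S$ into two tori with two holes each.

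The curve $\Gamma_{\kappa_*}$ consists of two arcs joining the saddles $P_\pm$ given by $s=\pm s_*$, $v=\pi$. Point reflection in $O$ preserves $F$, reverses the height, and exchanges the two saddles and the two tori. So the necks open on opposite sides, and we have a bead, with exactly two of its four outer arcs on each torus. Its translate by $e$ is a bead of the opposite color. There are no other singular points. Hence $(\kappa_*u+w,\,0)$ is a wall, with $y=\pm w/2\pi$.

\paragraph*{\bf The good point} By the symmetry $e$, we have $a_+=a_-$ at $t=0$ for all nearby $H$. So in the model of Lemma~\ref{lem:wall},
\[
a(H)=\pm H\big(P_+(H)-P_-(H)\big),\qquad c(H)=H(\tilde e),
\]
where $\tilde e$ is congruent to $e$ modulo the period lattice. Thus $\gamma=1/2$. Since $P_\pm(H)$ are critical points of $H$ on $S$, at the wall
\[
|\partial_ya|=|y(P_+-P_-)|=\kappa_*s_*/\pi.
\]
Exchanging the names of the two tori reverses $y$, so we may assume that $\varepsilon>0$. Finally, $g_{\kappa_*}(s_*)=1$ gives $\cos\kappa_*s_*=1+\cos s_*>0$, so $\kappa_*s_*<\pi/2$. Therefore $0<\varepsilon<1/2=\gamma$, and the wall is a good point. It persists for nearby laws, and Theorem~\ref{thm:model} proves Theorem~\ref{thm:main}(2).\qed

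\paragraph*{\bf The exact dimension} Our construction uses only directions that come very close to the boundary of a zone at every stage, so we do not expect $3/2$ to be sharp.

\begin{ques}
Does $\dim_H\Ch(F)$ take the same value for all generic $F\in\mathcal C$?
\end{ques}

\end{document}
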